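# Restricted volumes and the non-Kähler locus: a proof of the Collins–Tosatti conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collins and Tosatti conjectured that the non-Kähler locus of a pseudoeffective $(1,1)$-class on a compact Kähler manifold is the union of the subvarieties on which its numerical restricted volume vanishes. We prove this conjecture, more generally on manifolds in Fujiki's class $\mathcal C$, and with a Hölder rate of vanishing. It follows that moving Seshadri constants of transcendental classes are continuous and are computed by restricted volumes. The proof glues plurisubharmonic functions in a pinched neighbourhood of a subvariety, with quantitative control of the pinching.

## 1. Introduction

Let $X$ be a connected compact complex manifold of dimension $n\ge1$ with a Hermitian form $\omega$, and put $dd^c=\frac i\pi\partial\bar\partial$. Let $\alpha\in H^{1,1}_{BC}(X,\mathbb R)$ be a pseudoeffective class with smooth representative $\theta$.

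A *Kähler current* is a closed $(1,1)$-current dominating a positive multiple of $\omega$, and $\alpha$ is *big* if it contains one. The *non-Kähler locus* $E_{nK}(\alpha)$ is the set of points at which every Kähler current in $\alpha$ has positive Lelong number. It is an analytic set [B2], equal to $X$ exactly when $\alpha$ is not big.

For an irreducible analytic set $V\subset X$ of dimension $k\ge1$, put
$$
\operatorname{vol}_V(\alpha,\varepsilon)=\sup_\psi\int_{V_{\rm reg}\cap\{\psi>-\infty\}}(\theta+\varepsilon\omega+dd^c\psi)^k .
$$
Here $\psi$ runs over the quasi-psh functions with analytic singularities such that $\theta+\varepsilon\omega+dd^c\psi\ge0$ and $\psi|_V\not\equiv-\infty$, and $\sup\emptyset=0$. The *numerical restricted volume* and the *null locus* [B1, CT3] are
$$
\langle\alpha^k\rangle_{X|V}=\lim_{\varepsilon\downarrow0}\operatorname{vol}_V(\alpha,\varepsilon),
\qquad
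\operatorname{Null}(\alpha)=\bigcup_{\langle\alpha^{\dim V}\rangle_{X|V}=0}V .
$$

**Conjecture** (Collins–Tosatti [CT3, Conjecture 1.1]). *If $X$ is Kähler, then $E_{nK}(\alpha)=\operatorname{Null}(\alpha)$. Equivalently, $\langle\alpha^{\dim V}\rangle_{X|V}=0$ for every irreducible component $V$ of $E_{nK}(\alpha)$.*

### Previously known cases

For big classes, the conjecture was known in the following cases.

* $X$ is projective and $\alpha$ is the class of an $\mathbb R$-divisor. This is due to Ein–Lazarsfeld–Mustață–Nakamaye–Popa [ELMNP, Theorem 5.7], extending Nakamaye [N]; see [CT3, Proposition 1.4].
* $\alpha$ is nef [CT2], or has a Zariski decomposition on a bimeromorphic model [CT3]. This covers surfaces.
* $V$ is a divisor. For projective $X$ this follows from [WN1]; see [CT3, Proposition 1.5]. For Kähler $X$ it is due to Witt Nyström [WN3] and Vu [V]. It is also a corollary of Tosatti's recent proof of the transcendental Morse inequality [T, Corollary 1.3].

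To my knowledge, the conjecture was open for components of codimension at least two, already for curves in projective threefolds.

### New results

**Theorem A.** *Let $X$ be a connected compact Kähler manifold, or more generally a connected compact complex manifold in Fujiki's class $\mathcal C$. Let $\alpha$ be pseudoeffective and let $V$ be an irreducible component of $E_{nK}(\alpha)$. Then $k=\dim V\ge1$, and there are $C,\kappa>0$ such that*
$$
\operatorname{vol}_V(\alpha,\varepsilon)\le C\varepsilon^{\kappa}\qquad(0<\varepsilon\le1). \tag{1.1}
$$
*In particular $\langle\alpha^k\rangle_{X|V}=0$, and*
$$E_{nK}(\alpha)=\operatorname{Null}(\alpha).$$
*Moreover, $\langle\beta^k\rangle_{X|V}=O(\|\beta-\alpha\|^\kappa)$ as the pseudoeffective class $\beta$ tends to $\alpha$.*

Recall the moving Seshadri constant $\varepsilon(\|\alpha\|,x)$. It is $0$ if $x\in E_{nK}(\alpha)$. Otherwise it is the supremum of the Seshadri constants $\varepsilon(\beta,\mu^{-1}(x))$ over all decompositions $\mu^*\alpha=\beta+\{E\}$. Here $\mu$ is a modification that is an isomorphism near $x$, $\beta$ is a Kähler class, and $E$ is an effective $\mathbb R$-divisor avoiding $\mu^{-1}(x)$.

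Collins and Tosatti proved the following statements assuming their conjecture [CT3, Theorems 1.6–1.8]. Theorem A makes them unconditional.

**Corollary B.** *Let $X$ be a compact Kähler manifold and $x\in X$.*

1. *For every pseudoeffective class $\alpha$,*
$$\varepsilon(\|\alpha\|,x)=\inf_{V\ni x}\left(\frac{\langle\alpha^{\dim V}\rangle_{X|V}}{\operatorname{mult}_xV}\right)^{1/\dim V},$$
*where $V$ runs over the irreducible subvarieties of positive dimension through $x$.*
2. *The function $\alpha\mapsto\varepsilon(\|\alpha\|,x)$ is continuous on $H^{1,1}(X,\mathbb R)$.*
3. *If a big class $\alpha$ contains a closed positive current that is a smooth Kähler form on an open set $U$, then $U\cap E_{nK}(\alpha)=\emptyset$.*

### The method

The starting point is the key idea of the extension theorem of Collins and Tosatti [CT1]. One extends a potential locally from $V$ and glues the extensions by Richberg's method [R] in a *pinched* neighbourhood $\{\operatorname{dist}(\cdot,V)<R\}$. A global potential with a small pole along $V$ then takes over wherever that gluing fails.

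In [CT1], and in the recent general extension theorem [NPSWZ], the ambient form is positive, so the pole can be made as small as the pinching requires. Here it cannot. A potential for $\theta+\omega/m$ gives a Kähler current in $\alpha$ only after adding a pole of size about $1/m$. On the other hand, the obvious pinching radius for such a potential $\phi$ is about $e^{m\phi}$. The resulting cost $\frac1m\log R$ does not tend to zero.

Two steps remove this obstruction.

* Proposition 3.1 is a gluing theorem in which the admissible size of the pole depends only on the positivity of the potential on $V$.
* Lemma 4.1 gives a much larger pinching radius, expressed through *differences* of potentials at successive scales.

If the restricted volumes decay slowly, a lemma of Darvas–Di Nezza–Lu allows these differences to be absorbed on $V$.

## 2. Preliminaries

For a smooth real $(1,1)$-form $\gamma$, not necessarily closed, $\operatorname{PSH}(X,\gamma)$ is the set of quasi-psh functions $\varphi\not\equiv-\infty$ with $\gamma+dd^c\varphi\ge0$. We write $\varphi\preceq\psi$ if $\varphi\le\psi+C$ for some constant $C$. If $\operatorname{PSH}(X,\gamma)$ is nonempty, it has a greatest element for $\preceq$, namely the regularized supremum of its nonpositive members.

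Let $\mathcal I$ be a coherent ideal sheaf and $c>0$. We say that $\varphi$ has *type* $(\mathcal I,c)$ if locally $\varphi=c\log|F|+O(1)$, where $F$ is a tuple of generators of $\mathcal I$. It has *analytic singularities* if the remainder can be taken smooth.

Let $V$ be a connected compact Kähler manifold of dimension $k$. For $\gamma$ closed and $u\in\operatorname{PSH}(V,\gamma)$, we denote the non-pluripolar mass [BEGZ] by
$$\mathsf m(\gamma,u)=\int_V\langle(\gamma+dd^cu)^k\rangle.$$

Besides resolution of singularities and standard $L^2$ theory, we use four published results.

**(F1)** [B2, Theorem 3.17]. A big class $\alpha$ on a compact complex manifold contains a Kähler current with analytic singularities whose polar set is $E_{nK}(\alpha)$.

**(F2)** [WN2], with multilinearity of the non-pluripolar product. Let $\gamma\le\gamma'$ be closed forms on $V$, and let $u\in\operatorname{PSH}(V,\gamma)$ and $u'\in\operatorname{PSH}(V,\gamma')$. If $u\preceq u'$, then $\mathsf m(\gamma,u)\le\mathsf m(\gamma',u')$.

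**(F3)** [DDL, Lemma 4.3]. Let $\gamma$ be closed, let $u\le u'$ belong to $\operatorname{PSH}(V,\gamma)$, and let $t>0$. If
$$\mathsf m(\gamma,u)>\big(1-(1+t)^{-k}\big)\,\mathsf m(\gamma,u'),$$
then some $h\in\operatorname{PSH}(V,\gamma)$ satisfies $h+tu'\le(1+t)u$.

**(F4)** [P2]. If $\beta,\xi$ are nef classes on $V$ and $\beta^k>k\,\beta^{k-1}\cdot\xi$, then $\beta-\xi$ is big.

We also need three lemmas.

**Lemma 2.1** (patching). *Let $\Omega_1,\dots,\Omega_p$ be an open cover of a complex manifold $Y$. Let $f_j$ be quasi-psh near $\overline{\Omega_j}$, with $\gamma+dd^cf_j\ge0$ on $\Omega_j$, and put $f(x)=\max\{f_j(x):x\in\Omega_j\}$. If $f_j\le f$ on $\partial\Omega_j$ for every $j$, then $f\in\operatorname{PSH}(Y,\gamma)$. If moreover all $e^{f_j}$ are continuous, so is $e^f$.*

*Proof.* By hypothesis $f(x)=\max\{f_j(x):x\in\overline{\Omega_j}\}$, so $f$ is upper semicontinuous. When the $e^{f_j}$ are continuous, the original formula gives lower semicontinuity.

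It remains to show that $f+h$ is psh for every local smooth $h$ with $dd^ch\ge\gamma$. Given $x$, choose $j$ with $x\in\Omega_j$ and $f(x)=f_j(x)$. Since $f\ge f_j$ near $x$, the function $f+h$ satisfies the sub-mean inequality on small circles centred at $x$. ∎

The next lemma is Demailly's regularization [D] with loss of positivity $O(1/m)$; compare [DPS, P1]. The rate is essential for us, so we include the proof.

**Lemma 2.2.** *There is $N\ge4$, depending only on $(X,\omega)$, with the following property. For every $m\ge1$ and $\varphi\in\operatorname{PSH}(X,\theta+\frac1m\omega)$ there is $\tilde\varphi\in\operatorname{PSH}(X,\theta+\frac Nm\omega)$ such that $\varphi\preceq\tilde\varphi$, the function $e^{\tilde\varphi}$ is continuous, and $\tilde\varphi$ has type $(\mathcal J,1/m)$ for a coherent ideal $\mathcal J$.*

*Proof.* Choose finitely many coordinate balls $D_a=\{|z_a|<3\}$, with coordinates defined near their closures, such that the balls $\{|z_a|<1\}$ cover $X$. Write $\theta=dd^ch_a$ on $D_a$. For a constant $A$ depending only on the charts and $\omega$, the weight
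$$\Theta_a=m(\varphi+h_a)+A|z_a|^2$$
satisfies $dd^c\Theta_a\ge dd^c|z_a|^2$. For $f\in\mathcal O(D_a)$ put
$$\|f\|_a^2=\int_{D_a}|f|^2e^{-2\Theta_a}\omega^n,\qquad B_a(x)=e^{-2mh_a(x)}\sup_{\|f\|_a\le1}|f(x)|^2 .$$

The following properties are standard [D, §3; DPS].

* $B_a$ is continuous and $\frac1{2m}\log B_a$ is $\theta$-psh.
* $B_a\ge C^{-1}e^{2m\varphi}$, by the Ohsawa–Takegoshi theorem.
* $B_a$ is locally comparable to $|F|^2$, where $F$ generates the multiplier ideal $\mathcal J$ of germs $f$ with $|f|^2e^{-2m\varphi}$ locally integrable.

We claim that
$$B_b\le C_0B_a\quad\text{on }\{|z_a|\le2\}\cap\{|z_b|\le2\}, \tag{2.1}$$
with $C_0\ge1$ independent of $m$, $\varphi$ and $\theta$.

Let $x$ lie in this set. Let $D\subset D_a\cap D_b$ be a $z_a$-ball centred at $x$, of a fixed radius, and let $\xi$ be a cutoff supported in $D$ and equal to $1$ on the half ball. On $D$ write $h_a-h_b=\operatorname{Re}g$ with $g$ holomorphic. If $\|f\|_b\le1$, then $f'=fe^{mg}$ satisfies $|f'|e^{-mh_a}=|f|e^{-mh_b}$. Hence $\int_D|f'|^2e^{-2\Theta_a}\omega^n\le C$.

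Hörmander's theorem gives a solution of $\bar\partial s=f'\bar\partial\xi$ on $D_a$ with
$$\int_{D_a}|s|^2\,|z_a-z_a(x)|^{-2n}e^{-2\Theta_a}\omega^n\le C .$$
The function $s$ is holomorphic near $x$, so it vanishes at $x$. Thus $\xi f'-s$ is holomorphic on $D_a$, has norm at most $C$, and equals $f'(x)$ at $x$. These constants depend only on the charts and $\omega$, which proves (2.1).

Now set
$$\tilde\varphi(x)=\max_{a:\,|z_a(x)|<2}\ \frac1{2m}\Big(\log B_a(x)-(\log C_0)|z_a(x)|^2\Big).$$
By (2.1), at a point with $|z_b|=2$ the $b$-th expression is dominated by the $a$-th whenever $|z_a|<1$. Lemma 2.1 applies and gives all the assertions. ∎

**Lemma 2.3.** *Let $(V,\omega)$ be a connected compact Kähler manifold of dimension $k\ge1$, and put $c_1=(2^kk\int_V\omega^k)^{-1}$. Let $\gamma\le2\omega$ be closed, and let $\phi\in\operatorname{PSH}(V,\gamma)$ have some type $(\mathcal I,c)$ and mass $M=\mathsf m(\gamma,\phi)>0$. Then there is a quasi-psh function $u\le\phi$ with $\gamma+dd^cu\ge c_1M\omega$.*

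*Proof.* Let $\mu:V'\to V$ be a principalization of $\mathcal I$, with $V'$ Kähler. Then
$$\mu^*(\gamma+dd^c\phi)=[D]+Q,$$
where $D$ is an effective $\mathbb R$-divisor and $Q\ge0$ has locally bounded potentials. The class $\beta=\{Q\}$ is nef [D], and $\beta^k=M$.

The class $\xi=\mu^*\{\omega\}$ is nef and $2\xi-\beta$ is pseudoeffective. Therefore
$$\beta^{k-1}\cdot\xi\le2\beta^{k-2}\cdot\xi^2\le\dots\le2^{k-1}\xi^k,$$
and so $k\beta^{k-1}\cdot(c_1M\xi)\le M/2$. By (F4), there is $g\in L^1$ with $Q-c_1M\mu^*\omega+dd^cg\ge0$. Locally $g$ is a psh function plus a bounded function, so we may assume $g\le0$.

The function $\phi\circ\mu+g$ agrees almost everywhere with a $\mu^*(\gamma-c_1M\omega)$-psh function. This descends to some $u\in\operatorname{PSH}(V,\gamma-c_1M\omega)$. We have $u\le\phi$ almost everywhere, hence everywhere. ∎

## 3. Gluing in a pinched neighbourhood

Let $d$ be the distance defined by $\omega$, and let $d_V=d(\cdot,V)$.

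**Proposition 3.1.** *Let $V\subsetneq X$ be a connected compact complex submanifold of dimension $k\ge1$ such that $\omega|_V$ is Kähler. There is $\tau=\tau(X,\omega,V)>0$ with the following property. Let $\delta>0$ and $0<c\le\tau\delta$. Suppose we are given*

* *a quasi-psh function $\Psi$ on $X$ such that $\theta+dd^c\Psi$ is a Kähler current,*
* *a function $u\in\operatorname{PSH}(V,\theta-\delta\omega)$,*
* *a continuous function $R:X\to[0,\infty)$ that is not identically zero on $V$.*

*Suppose that, for some constant $C$,*
$$
u(y)+c\log\frac{d_V(x)}{R(x)}\le\Psi(x)+C
\quad\text{whenever }x\in X\setminus V,\ y\in V,\ d(x,y)\le R(x). \tag{3.1}
$$
*Then $V\not\subset E_{nK}(\alpha)$.*

We extend $u$ by taking its supremum over balls whose radius is the distance to $V$. Such suprema are convex in the logarithm of the radius, a fact used for gluing in [D, BK]. Where the slope is at most $c$, the extensions from different charts differ by $O(c)$. Where it is larger, they lie below $\Psi$.

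*Proof.* **Step 1: charts.** Choose finitely many charts
$$(z_j,w_j):W_j\to\{|z|<4\}\times\{|w|<1\}\subset\mathbb C^k\times\mathbb C^{n-k},$$
defined near $\overline{W_j}$, such that $V\cap W_j=\{w_j=0\}$ and the sets $\{|z_j|<1\}$ cover $V$. They are $L$-bi-Lipschitz for some $L\ge1$. Put $Q_j=\{|z_j|\le2,\ |w_j|\le\frac12\}$.

Choose $0<r_0<1/(2L)$ so small that:

* the closed $r_0$-ball about any point of $Q_j$ lies in $W_j$;
* the sets $\{|z_j|<1,\ |w_j|<\frac12\}$ cover $\{d_V\le r_0\}$.

Then
$$L^{-1}|w_j|\le d_V\le L|w_j|\quad\text{on }Q_j\cap\{d_V\le r_0\}. \tag{3.2}$$
In particular $|w_j|<\frac12$ on this set.

Choose $\eta_0>0$ with $\eta_0\,dd^c|z_j|^2\le\omega/4$ on each $W_j$, and put
$$K=2L^4,\qquad\tau=\eta_0/\log K,\qquad\eta=\eta_0\delta .$$
Thus $c\log K\le\eta$. Multiplying $R$ by a small constant preserves (3.1), with a new $C$. So we may assume $R\le r_0$.

**Step 2: local extensions.** Write $(\theta-\delta\omega)|_V=dd^ch_j$ with $h_j$ smooth near $\{|z|\le4\}$. Let $H$ be a common Lipschitz constant for the $h_j$. For $x\in W_j$ with $|z_j(x)|<3$, and for $0\le r<1$, put
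$$M_j(x,r)=\sup_{|\zeta|\le r}(u+h_j)(z_j(x)+\zeta)-h_j(z_j(x)).$$
Since $u+h_j$ is psh, for $r>0$ this is a finite, nondecreasing, convex function of $\log r$. Define
$$U_j(x)=M_j(x,|w_j(x)|)+A|w_j(x)|^2-\eta|z_j(x)|^2 ,$$
with $A>0$ to be chosen.

Letting $\Lambda$ range over linear maps $\mathbb C^{n-k}\to\mathbb C^k$, we have
$$\sup_{|\zeta|\le|w|}(u+h_j)(z+\zeta)=\max_{\|\Lambda\|\le1}(u+h_j)(z+\Lambda w).$$
This is upper semicontinuous by compactness, and hence psh in $(z,w)$. Consequently
$$\theta+dd^cU_j\ge\theta-dd^c(h_j\circ z_j)+A\,dd^c|w_j|^2-\tfrac\delta4\omega .$$

The smooth form $\theta-dd^c(h_j\circ z_j)$ restricts to $\delta\omega$ on $TV$. For large $A$, its sum with $A\,dd^c|w_j|^2$ therefore exceeds $\frac\delta2\omega$ at every point of $V\cap Q_j$. Fix such an $A$. Then there is $r_1>0$ such that
$$\theta+dd^cU_j\ge\tfrac\delta4\omega\quad\text{near }Q_j\cap\{d_V\le r_1\}. \tag{3.3}$$

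Choose $0<\sigma\le1/(4KL^2)$ such that $\sigma r_0\le r_1$ and
$$H(1+K)Lt+AL^2t^2\le\eta\qquad(0\le t\le\sigma r_0). \tag{3.4}$$
None of these choices depends on $u$. After subtracting a constant from $u$, we may thus assume that (3.1) holds with $C=-H-\eta+c\log\sigma$.

**Step 3: three estimates.** Let $x\in Q_j$ satisfy $0<t:=d_V(x)\le\sigma R(x)$, and put $r=R(x)/(2L)$. We abbreviate $w_j=w_j(x)$. By (3.2) and the choice of $\sigma$,
$$1\le\frac{\sigma R(x)}{t}\le\frac{r}{2K|w_j|}. \tag{3.5}$$
Every $y\in V\cap W_j$ with $|z_j(y)-z_j(x)|\le r$ satisfies $d(x,y)\le L(r+|w_j|)\le R(x)$. Hence (3.1) gives the first estimate:
$$M_j(x,r)\le\Psi(x)-\eta+c\log\frac{\sigma R(x)}t. \tag{3.6}$$

The second estimate is
$$M_j(x,K|w_j|)\le\max\big\{\Psi(x),\ M_j(x,|w_j|)+c\log K\big\}. \tag{3.7}$$
Indeed, suppose the left side exceeds the second entry of the maximum. By convexity, the slope of $M_j(x,\cdot)$ in the logarithm of the radius is then at least $c$ between the radii $K|w_j|$ and $r$. With (3.5) and (3.6), this gives
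$$M_j(x,K|w_j|)\le M_j(x,r)-c\log\frac r{K|w_j|}\le\Psi(x).$$

For the third estimate, suppose also that $x\in Q_i$. If $y\in V\cap W_j$ and $|z_j(y)-z_j(x)|\le|w_j|$, then $d(x,y)\le2L^2t\le r_0$. So $y\in W_i$, and $|z_i(y)-z_i(x)|\le2L^3t\le K|w_i|$. Accounting for the variation of $h_i$ and $h_j$, we obtain
$$M_j(x,|w_j|)\le M_i(x,K|w_i|)+H(1+K)Lt. \tag{3.8}$$

**Step 4: gluing.** Put $\Omega_j=\{x\in\operatorname{int}Q_j:0<d_V(x)<\sigma R(x)\}$. On $X\setminus V$ define
$$\Phi(x)=\max\big(\{\Psi(x)\}\cup\{U_j(x):x\in\Omega_j\}\big).$$
We check that $U_j(x)\le\Phi(x)$ for $x\in\partial\Omega_j\setminus V$. Since $|w_j(x)|<\frac12$, there are two cases.

*Case 1: $d_V(x)=\sigma R(x)$.* Then (3.4) and (3.6) give $U_j(x)\le M_j(x,r)+\eta\le\Psi(x)$.

*Case 2: $d_V(x)<\sigma R(x)$ and $|z_j(x)|=2$.* Choose $i$ with $x\in\Omega_i$ and $|z_i(x)|<1$. By (3.8), (3.4), and (3.7) for the index $i$,
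$$
\begin{aligned}
U_j(x)&\le M_i(x,K|w_i|)+\eta-4\eta\\
&\le\max\{\Psi(x),\,M_i(x,|w_i|)-2\eta\}\\
&\le\max\{\Psi(x),U_i(x)\}.
\end{aligned}
$$

Lemma 2.1 and (3.3) now show that $\theta+dd^c\Phi\ge\delta'\omega$ on $X\setminus V$ for some $\delta'>0$. Since $\Phi$ is bounded above, it extends across $V$ as a quasi-psh function satisfying the same inequality.

Finally, choose $y\in V$ with $R(y)>0$ and $u(y)>-\infty$, and choose $i$ with $|z_i(y)|<1$. For small $w\ne0$, the point $(z_i(y),w)$ lies in $\Omega_i$, and $\Phi\ge u(y)-\eta$ there. Upper semicontinuity gives $\Phi(y)>-\infty$. So the Kähler current $\theta+dd^c\Phi$ has zero Lelong number at $y$. ∎

## 4. Proof of Theorem A

### 4.1. Reductions

The set $E_{nK}(\alpha)$ has no isolated point. If it had one, take the potential $\rho$ given by (F1), and replace it in a small coordinate ball about that point by $\max\{\rho,A|z|^2-B\}$. For $A$ large, and then $B$ large, this gives a Kähler current with bounded potential near the point, a contradiction. Thus $k\ge1$.

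There is a composition $\mu:X'\to X$ of blow-ups with smooth centres, which is an isomorphism over the generic point of $V$, such that the strict transform $V'$ is smooth and Kähler. When $X$ is Kähler, an embedded resolution suffices. In general, the resolved $V$ is in class $\mathcal C$ [F], so it becomes Kähler after finitely many blow-ups with smooth centres [DP, Theorem 3.4 and its proof]. We blow up the same centres in the ambient manifold.

Away from the exceptional divisors and their images, $\mu$ identifies $E_{nK}(\mu^*\alpha)$ with $E_{nK}(\alpha)$. Indeed, Kähler currents push forward to Kähler currents. Conversely, the pullback of a Kähler current becomes a Kähler current after adding $dd^c$ of a suitable quasi-psh function that is smooth off the exceptional divisors. Hence $V'$ is an irreducible component of $E_{nK}(\mu^*\alpha)$.

Choose a Hermitian form $\omega'$ on $X'$ whose restriction to $V'$ is Kähler. Scale it so that $\mu^*\omega\le\omega'$ and $-\omega'\le\mu^*\theta\le\omega'$. Pulling back potentials gives $\operatorname{vol}_V(\alpha,\varepsilon)\le\operatorname{vol}_{V'}(\mu^*\alpha,\varepsilon)$. To prove (1.1), we may therefore assume that
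$$V\text{ is smooth},\qquad\omega|_V\text{ is Kähler},\qquad-\omega\le\theta\le\omega .$$

### 4.2. A sequence of potentials

Let $N$ be as in Lemma 2.2. For $j\ge0$ put $\theta_j=\theta+N^{-j}\omega$ and
$$v_j=\sup\big\{\mathsf m(\theta_j|_V,\psi|_V):\ \psi\in\operatorname{PSH}(X,\theta_j),\ \psi|_V\not\equiv-\infty\big\}.$$
From now on all masses are computed on $V$. By (F2), the $v_j$ are finite and nonincreasing. Also $\operatorname{vol}_V(\alpha,\varepsilon)\le v_j$ when $\varepsilon\le N^{-j}$. It thus suffices to prove that
$$v_j=O(q^j)\quad\text{for some }q\in(0,1), \tag{4.1}$$
since this gives (1.1) with $\kappa=\log(1/q)/\log N$.

Put $\phi_0=0$. For $j\ge1$, apply Lemma 2.2 with $m=N^{j+1}$ to a least singular element of $\operatorname{PSH}(X,\theta_{j+1})$, and call the result $\phi_j$. For all $j\ge0$:

* **(a)** $\phi_j\in\operatorname{PSH}(X,\theta_j)$;
* **(b)** $\psi\preceq\phi_j$ for every $\psi\in\operatorname{PSH}(X,\theta_{j+1})$;
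* **(c)** $e^{\phi_j}$ is continuous, and $\phi_j$ has type $(\mathcal J_j,N^{-j-1})$ for some $\mathcal J_j$.

By (a) and (b), we may subtract constants so that
$$0=\phi_0\ge\phi_1\ge\phi_2\ge\cdots .$$
If $v_{j+1}>0$, then $\phi_j|_V\not\equiv-\infty$ by (b), and (F2) gives
$$v_{j+1}\le\mathsf m(\theta_i,\phi_j)\le\mathsf m(\theta_i,\phi_i)\le v_i\qquad(0\le i\le j). \tag{4.2}$$
In that case Lemma 2.3 provides a quasi-psh function $u_*$ on $V$ with
$$u_*\le\phi_j|_V,\qquad\theta|_V+dd^cu_*\ge(c_1v_{j+1}-N^{-j})\,\omega|_V. \tag{4.3}$$

If $\alpha$ is not big, then $V=X$, and (4.3) forces $v_{j+1}\le N^{-j}/c_1$. This proves (4.1) in that case.

Assume from now on that $\alpha$ is big, so $V\ne X$. Let $Z$ be the union of the other components of $E_{nK}(\alpha)$. Choose a function $\chi\le0$ of type $(\mathcal I_Z,1)$, with $e^\chi$ continuous and $dd^c\chi\ge-C_\chi\omega$, as in [DP, Lemma 2.1]. Take $\chi=0$ if $Z$ is empty. Since $V\not\subset Z$, we have $\chi|_V\not\equiv-\infty$.

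By (F1), there is a function $\rho$ with analytic singularities exactly along $V\cup Z$ such that $\theta+dd^c\rho\ge\varepsilon_0\omega$ for some $\varepsilon_0>0$. By the Nullstellensatz and compactness, the ideal defining its singularities contains a power of $\mathcal I_V\mathcal I_Z$. Hence, for some $a>0$,
$$\rho\ge a(\log d_V+\chi)-C. \tag{4.4}$$
This is where we use that $V$ is a component of $E_{nK}(\alpha)$.

### 4.3. The pinching radius

On the set $\{\chi+\phi_j>-\infty\}$ define
$$R_j=\exp\Big(\chi+\sum_{i=0}^{j-1}N^{i+2}(\phi_{i+1}-\phi_i)\Big), \tag{4.5}$$
and put $R_j=0$ elsewhere. Since $0\le R_j\le e^{\chi+\phi_j}\le1$, the function $R_j$ is continuous on $X$.

**Lemma 4.1.** *For every $j\ge0$ there are $\sigma_j,C_j>0$ with the following property. If $R_j(x)>0$ and $d(x,y)\le\sigma_jR_j(x)$, then each of the functions $f=\chi,\phi_0,\dots,\phi_j$ is finite at $y$ and satisfies $|f(y)-f(x)|\le C_j$.*

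*Proof.* Constants in this proof may depend on $j$, but not on $x$ or $y$. Cover $X$ by finitely many charts in which $e^\chi$ and $e^{N^{j+1}\phi_j}$ are comparable to the norms of holomorphic tuples $G$ and $F$, defined near the closure of the chart. Every sufficiently small ball lies in one of these charts.

For $j=0$, the radius $R_0=e^\chi$ is comparable to $|G|$. Since $G$ is Lipschitz, we have $|G(y)-G(x)|\le\frac12|G(x)|$ if $\sigma_0$ is small. This proves the case $j=0$.

Let $j\ge1$, assume the assertion for $j-1$, and put $m=N^{j+1}$. Where $R_j>0$ we have
$$R_j=R_{j-1}\,e^{m(\phi_j-\phi_{j-1})}\le R_{j-1}.$$
Decrease $\sigma_{j-1}$ so that every ball of that radius lies in a chart. On the ball of radius $\sigma_{j-1}R_{j-1}(x)$ about $x$, the induction hypothesis gives
$$|F|\le Ce^{m\phi_j}\le Ce^{m\phi_{j-1}}\le C'e^{m\phi_{j-1}(x)}.$$
Cauchy's estimates now show that, for $d(x,y)$ at most a small constant times $R_{j-1}(x)$,
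$$
|F(y)-F(x)|\le C\,\frac{d(x,y)}{R_{j-1}(x)}\,e^{m\phi_{j-1}(x)}
=C\,\frac{d(x,y)}{R_j(x)}\,e^{m\phi_j(x)}
\le C'\,\frac{d(x,y)}{R_j(x)}\,|F(x)| .
$$
For small $\sigma_j\le\sigma_{j-1}$, the right side is at most $\frac12|F(x)|$. This bounds $|\phi_j(y)-\phi_j(x)|$. The other functions are covered by the induction hypothesis. ∎

### 4.4. Proof of (4.1)

Put $b=2aN^2/\varepsilon_0$, and $t_s=2^{1-s}b$ for integers $s\ge1$. Choose $q\in(\frac12,1)$ such that
$$1-(1+t_s)^{-k}<q^{s+1}\qquad\text{for all }s\ge1. \tag{4.6}$$
This is possible because the left side is always less than $1$, and is at most $kt_s=O(2^{-s})$.

Suppose that the sequence $v_jq^{-j}$ is unbounded. Taking indices at which it reaches a new maximum, we find arbitrarily large $j$ such that
$$v_{j+1}\ge q^{j+1},\qquad v_{j+1}\ge q^{j+1-i}v_i\quad(0\le i\le j). \tag{4.7}$$
We show that Proposition 3.1 applies for every sufficiently large such $j$.

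**The global potential.** Put
$$\lambda=2N^{-j}/\varepsilon_0,\qquad c=a\lambda=bN^{-j-2},\qquad\Psi=(1-\lambda)\phi_j+\lambda\rho .$$
For large $j$ we have $\lambda<1$, and then $\theta+dd^c\Psi\ge N^{-j}\omega$. Since $\phi_j\le0$, inequality (4.4) gives
$$\Psi\ge\phi_j+c\chi+c\log d_V-C. \tag{4.8}$$

**The potential on $V$.** For $0\le i<j$, the inequalities (4.2), (4.7) and (4.6) give
$$\mathsf m(\theta_i,\phi_j)\ge q^{j-i+1}v_i>\big(1-(1+t_{j-i})^{-k}\big)\,\mathsf m(\theta_i,\phi_i).$$
By (F3), there is $u_i\in\operatorname{PSH}(V,\theta_i)$ such that
$$u_i\le\phi_j+t_{j-i}(\phi_j-\phi_i)\quad\text{on }V\cap\{\phi_j>-\infty\}. \tag{4.9}$$
With $u_*$ as in (4.3), define
$$u=\Big(\frac12+2^{-j-1}\Big)u_*+\sum_{i=0}^{j-1}2^{i-j-1}u_i+2c\,\chi|_V .$$

The coefficients of $u_*,u_0,\dots,u_{j-1}$ sum to $1$. Since $N\ge4$, we have $\sum_{i<j}2^{i-j-1}N^{-i}\le2^{-j}$ and $c\le b\,4^{-j}$. Hence, on $V$,
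$$\theta+dd^cu\ge\Big(\tfrac12c_1q^{j+1}-4^{-j}-2^{-j}-2bC_\chi4^{-j}\Big)\omega .$$

Put $\delta=\frac14c_1q^{j+1}$. The constants $c_1,b,C_\chi$ and $\tau$ do not depend on $j$, and $q>\frac12$. So for large $j$,
$$u\in\operatorname{PSH}(V,\theta-\delta\omega)\qquad\text{and}\qquad c\le\tau\delta .$$
Fix such a $j$ satisfying (4.7). Additive constants may now depend on it.

**The comparison.** For $i<j$ we have $2^{i-j-1}t_{j-i}=b\,4^{i-j}\ge bN^{i-j}$ and $\phi_j-\phi_i\le\phi_{i+1}-\phi_i\le0$. On $V\cap\{R_j>0\}$, the relations (4.3), (4.9) and (4.5) therefore give
$$
\begin{aligned}
u&\le\phi_j+2c\chi+b\sum_{i=0}^{j-1}4^{i-j}(\phi_j-\phi_i)\\
&\le\phi_j+2c\chi+b\sum_{i=0}^{j-1}N^{i-j}(\phi_{i+1}-\phi_i)\\
&=\phi_j+c\chi+c\log R_j .
\end{aligned}\tag{4.10}
$$

Put $R=\sigma_jR_j$. This function is continuous, and it is not identically zero on $V$ because $\chi|_V$ and $\phi_j|_V$ are finite almost everywhere.

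Let $x\notin V$ and $y\in V$ satisfy $d(x,y)\le R(x)$, so that $R_j(x)>0$. The right side of (4.10) is a linear combination of $\chi,\phi_0,\dots,\phi_j$. Lemma 4.1 thus gives
$$u(y)\le\phi_j(x)+c\chi(x)+c\log R(x)+C .$$
Together with (4.8), this yields
$$u(y)+c\log\frac{d_V(x)}{R(x)}\le\Psi(x)+C,$$
which is (3.1).

Proposition 3.1 now gives $V\not\subset E_{nK}(\alpha)$, a contradiction. This proves (4.1), and hence (1.1).

### 4.5. The remaining assertions

We return to the original manifold $X$. By (1.1), every component of $E_{nK}(\alpha)$ lies in $\operatorname{Null}(\alpha)$.

Conversely, let $Y\not\subset E_{nK}(\alpha)$ be irreducible of dimension $p\ge1$. Then $\alpha$ is big, and the current $T\ge\varepsilon_0\omega$ given by (F1) is smooth at the generic point of $Y$. Hence
$$\langle\alpha^p\rangle_{X|Y}\ge\varepsilon_0^p\int_Y\omega^p>0.$$
So $\operatorname{Null}(\alpha)\subset E_{nK}(\alpha)$, and the two sets are equal.

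Finally, $H^{1,1}_{BC}(X,\mathbb R)$ is finite-dimensional, so every class $\beta$ has a smooth representative $\theta'\le\theta+C\|\beta-\alpha\|\,\omega$. It follows from the definition that
$$\operatorname{vol}_V(\beta,\varepsilon)\le\operatorname{vol}_V\big(\alpha,\varepsilon+C\|\beta-\alpha\|\big).$$
Applying (1.1) and letting $\varepsilon\to0$ gives $\langle\beta^k\rangle_{X|V}=O(\|\beta-\alpha\|^\kappa)$. This completes the proof of Theorem A. ∎
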